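\documentclass[11pt]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[equation]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\bt}{\mathbf{t}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\title{The quantum volume of a spherical Fano variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

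\begin{document}

\begin{abstract}
The Brion--Kazarnovskii formula computes the volume of a spherical variety from its spherical data. We prove its quantum analogue for every smooth spherical Fano variety $X$. The pairing of the equivariant $J$-function of $X$ with the Gamma class equals the integral of $e^{-W}$ over the positive orthant, where $W$ is a Laurent polynomial built from the colors and boundary divisors of $X$. This is the mirror symmetric Gamma conjecture for these varieties. The proof rests on a criterion for that conjecture which applies to any Fano manifold having a torus action with isolated fixed points. As an application we extend Stade's integral identities for Whittaker functions to all multiplicity free spaces.
\end{abstract}
\maketitle

\section{Introduction}

Spherical varieties include toric varieties, flag varieties and complete symmetric varieties, and they are classified by combinatorial data \cite{Tim}. Hodges and Lakshmibai \cite{HL} classified the Grassmannian Schubert varieties that are spherical for a Levi subgroup. Their aim was to obtain test cases for a broader problem, that of reading the geometry of a spherical variety from its data. Their classification has since been extended to other flag varieties \cite{CS,GHY,Min}. This paper concerns the broader problem.

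The model for an answer is the formula of Brion and Kazarnovskii \cite{Br89,Kaz}. It expresses the volume $\int_Xe^L$ of a spherical variety as an integral of volumes of a flag variety over a polytope. The volume has a deformation that records the Gromov--Witten invariants of $X$. This is the \emph{quantum volume} \cite{Ir25}
\begin{equation}\label{e:Pi}
\Pi_X(L)=\int_X e^{L}\,\widehat\Gamma_X\sum_{\beta}e^{-L\cdot\beta}J_\beta(\lambda,-1),
\end{equation}
where $\widehat\Gamma_X$ is the Gamma class, the $J_\beta$ are the coefficients of Givental's $J$-function, and $\lambda$ is the equivariant parameter. For Fano $X$ one is led to ask the following.
\begin{enumerate}[label=(\arabic*)]
\item Is there a formula for $\Pi_X$ in terms of the spherical data?
\item Is $\Pi_X$ the integral of $e^{-W}$ over the positive orthant for some Laurent polynomial $W$?
\end{enumerate}
The second statement is the mirror symmetric Gamma conjecture for the structure sheaf; see \cite{Ir09,GI}. Iritani proved it for toric varieties \cite{Ir09}, and Chow proved it for flag varieties \cite{Chow}. For other spherical varieties, work on quantum cohomology has concerned particular families, such as the horospherical varieties of Picard rank one \cite{GPPS}. We answer both questions for all smooth spherical Fano varieties.

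To state the result, let $\D$ be the set of $B$-stable prime divisors of $X$, let $\Xi$ be its weight lattice, and let $F=G/P^-$ be the associated flag variety, with Schubert divisors $D_\alpha$. The spherical data provide a linear form $\rho(D)$ on $\Xi$ and integers $\kappa_D,e_{D\alpha}\in\{0,1,2\}$ for each $D\in\D$ (see Section~\ref{ss:sph}). For a real divisor $L=\sum b_DD$ and $\mu\in\Xi_\R$ put
\[
\ell_D(\mu)=b_D+\langle\rho(D),\mu\rangle,\qquad L_\mu=\sum_{\alpha,D}e_{D\alpha}\,\ell_D(\mu)\,D_\alpha .
\]

\begin{theorem}\label{t:main}
Let $X$ be a smooth spherical Fano variety. Then
\[
\Pi_X(L)=\int_{\Xi_\R}e^{\mu(\lambda)}\;\Pi_F(L_\mu)\prod_{D\in\D}\exp\bigl(-\kappa_De^{-\ell_D(\mu)}\bigr)\,d\mu ,
\]
where $d\mu$ is normalized by $\Xi$. Equivalently, $\Pi_X(L)=\int_{\R_{>0}^{\dim X}}e^{-W}\,\bt^{\nu(\lambda)}\,d\bt/\bt$ for the Laurent polynomial $W$ and the character $\bt^{\nu(\lambda)}$ defined in Section~\ref{s:proof}.
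\end{theorem}

In the classical formula one integrates $e^{\mu(\lambda)}\int_Fe^{L_\mu}$ over the polytope on which all $\ell_D\ge0$. In the quantum formula the sharp cutoff along the facets is replaced by a double exponential one.

The proof has a geometric part and an analytic part. By localization, $\Pi_X$ is a sum over the torus fixed points. In Proposition~\ref{p:deg} we degenerate the Cox ring of $X$ in order to compute the contribution of one fixed point, the source of the Bia\l ynicki-Birula decomposition, at integral values of $\lambda$. For toric and flag varieties every fixed point is a source for some one-parameter subgroup. A general spherical variety also has fixed points in non-closed orbits, and the degeneration does not reach these. Theorem~\ref{t:crit} shows that it does not have to: the contribution of the source forces all the others, by cancellation of poles and a theorem of Carlson. That theorem makes no use of sphericity.

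We do not treat non-Fano varieties. We also do not claim the original Gamma conjecture~I, which concerns the largest eigenvalue of quantum multiplication and fails already for some toric varieties \cite{GHIKLS}.

Section~\ref{s:prelim} collects the background. Section~\ref{s:sec} studies spaces of sections and contains the geometric part of the argument. The criterion is proved in Section~\ref{s:crit} and the main theorem in Section~\ref{s:proof}. Applications are given in Section~\ref{s:app}.

\section{Preliminaries}\label{s:prelim}

\subsection{Spherical varieties}\label{ss:sph}
Let $G$ be a connected complex reductive group with Borel subgroup $B=TU$. Let $X$ be a smooth projective spherical $G$-variety of dimension $n$. The set $X^T$ is finite. We refer to \cite[\S30]{Tim} for the facts in this subsection.

Let $\Xi$ be the lattice of weights $\mu$ of $B$-semi-invariant rational functions $f_\mu$, and put $\langle\rho(D),\mu\rangle=\operatorname{ord}_Df_\mu$. There is an exact sequence $0\to\Xi\to\Z^\D\to\Pic X\to0$, and $\sum_D\langle\rho(D),\mu\rangle D=-\mu$ in $H^2_T(X)$.

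Let $P$ be the stabilizer of the open $B$-orbit. Let $\Phi$ be the set of roots of its unipotent radical $U_P$, let $\Delta$ be the set of simple roots in $\Phi$, and put $\delta=\sum_{\gamma\in\Phi}\gamma$. The flag variety $F=G/P^-$ has Schubert divisors $D_\alpha$, $\alpha\in\Delta$. Its base point $o$ lies on none of them and has tangent weights $\Phi$.

A divisor in $\D$ that is not $G$-stable is a \emph{color}. For $\alpha\in\Delta$, the corresponding minimal parabolic subgroup moves either two colors (type $a$), or one color with $2\alpha$ a spherical root (type $2a$), or one color otherwise (type $b$). The type of a color does not depend on $\alpha$, and a color of type $2a$ is moved by only one simple root. Put $e_{D\alpha}=0$ if $\alpha$ does not move $D$, and define the remaining integers by the following table, in which $\alpha$ moves $D$.
\[
\begin{array}{c|cccc}
D & G\text{-stable} & a & 2a & b\\ \hline
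e_{D\alpha} & & 1 & 2 & 1\\
\kappa_D & 1 & 1 & 2 & 0\\
m_D & 1 & 1 & 1 & \langle\delta,\alpha^\vee\rangle\ge2
\end{array}
\]
The canonical section $s_D$ of $\mathcal O(D)$ has a weight whose pairing with $\alpha^\vee$ is $e_{D\alpha}$. The anticanonical formula of Brion and Luna gives
\begin{equation}\label{e:can}
c_1:=c_1^T(X)=\delta+\sum_Dm_DD,\qquad \langle\delta,\alpha^\vee\rangle=\sum_Dm_De_{D\alpha}.
\end{equation}

\subsection{The horospherical contraction of the Cox ring}
After passing to a finite cover of $G$, we may linearize all line bundles. Let $S$ be the torus with character group $\Pic X$, and write $\hat G=G\times S$, and likewise $\hat B$, $\hat T$. Let $R$ be the Cox ring of $X$ and $Y=\Spec R$. The universal $S$-torsor $Y^\circ\to X$ is open in $Y$, with complement of codimension at least two, and $R^U=\C[s_D:D\in\D]$ \cite{Br07}.

Popov's contraction \cite{Pop} is a flat affine $\hat G$-family $\Y\to\Spec\C[\tau]$ with $\C[\Y]^U=\C[\tau][s_D:D\in\D]$. Its fibers over $\tau\ne0$ are isomorphic to $Y$, and
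\begin{equation}\label{e:Y0}
\C[\Y_0]=\bigoplus_{(j_D)\in\mathbb N^\D}H^0\Bigl(F,\sum_{\alpha,D}j_De_{D\alpha}D_\alpha\Bigr).
\end{equation}
Let $\Y^*$ be the locus where no $s_{D'}$ vanishes. Let $\Y^D$ be the locus where no $s_{D'}$ with $D'\neq D$ vanishes, and put $A_D=\C[\tau][s_{D'}^{\pm1}:D'\ne D]$.

\begin{lemma}\label{l:chart}
We have $\Y^*\cong U_P\times\Gm^\D\times\A^1$, and the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $\kappa_D=1$, then $\Y^D\cong U_P\times\Spec A_D[s_D]$.
\item If $\kappa_D=2$, then $\Y^D\cong U_Q\times\Spec A_D[u_0,u_1,u_2]/(u_1^2-u_0u_2-\tau\omega)$ for a parabolic subgroup $Q$ and some $\omega\in A_D$. Here $u_0=s_D$. The group $\hat B$ acts compatibly on the smooth variety $\widetilde\Y^D=U_Q\times\Spec A_D[u_0,u_1]$ and preserves $\{u_0=u_1=0\}$.
\item If $\kappa_D\neq0$, then the fibers of $\Y^D$ over $\tau\ne0$ lie in $Y^\circ$.
\end{enumerate}
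\end{lemma}

\begin{proof}
Let $s$ be a $B$-eigenfunction and let $Q$ be the stabilizer of the line $\C s$. By the local structure theorem \cite[\S4]{Tim}, $\{s\ne0\}\cong U_Q\times\mathcal S$, where $\mathcal S$ is stable under the Levi subgroup of $Q$. Taking $s=\prod s_{D'}$ gives the description of $\Y^*$.

Now take $s=\prod_{D'\ne D}s_{D'}$. The highest weight vectors of $\C[\mathcal S]$ span $A_D[s_D]$. In case (a), every root of $\Delta$ moves a color other than $D$. Hence $Q=P$ and $\C[\mathcal S]=A_D[s_D]$.

In case (b), the Levi subgroup acquires the root $\alpha$ that moves $D$. By \eqref{e:can} we have $\langle\delta,\alpha^\vee\rangle=2$, so $\alpha$ is orthogonal to its other simple roots. Thus $s_D$ generates a three-dimensional module, with weight basis $u_0,u_1,u_2$. The invariant $u_1^2-u_0u_2$ lies in $A_D$, and it vanishes on $\Y_0$ by \eqref{e:Y0}. The resulting map from the stated algebra to $\C[\mathcal S]$ is bijective on highest weight vectors, hence bijective.

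These descriptions show that all $\hat B$-orbits in a fiber of $\Y^D$ have codimension at most one. This gives (c).
\end{proof}

\subsection{Quantum volumes}
Let $X$ be any Fano manifold with an action of a torus $T$ such that $X^T$ is finite. Put $J_0=1$, and for an effective class $\beta\neq0$ put
\[
J_\beta(\lambda,\hbar)=\mathrm{ev}_*\frac{[\overline M_{0,1}(X,\beta)]^{\mathrm{vir}}}{\hbar(\hbar-\psi)} .
\]
For all other $\beta$ put $J_\beta=0$. The restriction $J_{y,\beta}$ to $y\in X^T$ is a rational function, homogeneous of degree $-c_1\cdot\beta$, whose poles lie on rational hyperplanes.

The class $\widehat\Gamma_X$ is the product of $\Gamma(1+w)$ over the equivariant Chern roots $w$ of $TX$. The series \eqref{e:Pi} is summed in order of $c_1\cdot\beta$. It converges to a holomorphic function of $\lambda$ near $0$, because the quantum differential equation of a Fano manifold has polynomial coefficients and a regular singularity at the origin. Localization gives
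\begin{equation}\label{e:loc}
\Pi_X(L)=\sum_{y\in X^T}e^{L_y}\prod_{w\in T_yX}\Gamma(w)\sum_\beta e^{-L\cdot\beta}J_{y,\beta}(\lambda,-1),
\end{equation}
where $L_y$ is the restriction of $L$ to $y$ and $w$ runs over the tangent weights.

\subsection{Flag varieties}
We use Rietsch's mirror of $F$ \cite{Rie}, written in a Lusztig chart as in \cite{LT,Chow}. The identity below is the equivariant form of Chow's theorem.

\begin{theorem}[\cite{Chow}]\label{t:chow}
There are nonzero Laurent polynomials $E_\alpha$, $\alpha\in\Delta$, in variables $a_\gamma$, $\gamma\in\Phi$, with the following properties. Each $E_\alpha$ has positive coefficients and is homogeneous of degree $1-\langle\delta,\alpha^\vee\rangle$. For $W_F=\sum a_\gamma+\sum q_\alpha E_\alpha$ and $q_\alpha=e^{-b_\alpha}$,
\[
\Pi_F\Bigl(\sum b_\alpha D_\alpha\Bigr)=\int_{\R_{>0}^\Phi}e^{-W_F}\prod_\gamma a_\gamma^{\gamma(\lambda)}\frac{da_\gamma}{a_\gamma}.
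\]
\end{theorem}

Since the integral converges at $\lambda=0$, the origin is interior to the Newton polytope of $W_F$.

\section{Spaces of sections}\label{s:sec}

We begin with a version of the shift operator identity \cite{Ir17} for rational cocharacters. Here $X$ is any Fano manifold with finitely many $T$-fixed points. For a rational cocharacter $\sigma$ of $T$, let $X_\sigma$ be the fixed locus of $\exp(2\pi i\sigma)$. For $y\in X^T$, let $\sigma_y$ be the linear form $L\mapsto L_y(\sigma)$ on $\Pic^TX$. Curve classes are also linear forms on $\Pic^TX$. Put
\[
\Omega_{y,\sigma}=\prod_{w\in T_yX}\frac{\prod_{j\le0}(w+j\hbar)}{\prod_{j\le w(\sigma)}(w+j\hbar)},\qquad j\in w(\sigma)+\Z .
\]

\begin{lemma}\label{l:shift}
Let $\theta$ be a rational linear form on $\Pic^TX$ whose restriction to the characters of $T$ is $\sigma$. There is an equivariant class $\eta_\theta$ on $X_\sigma$, with coefficients that are rational in $(\lambda,\hbar)$ and regular at $\lambda=0$, $\hbar\neq0$, such that
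\[
\eta_\theta|_y=\Omega_{y,\sigma}\,J_{y,\theta-\sigma_y}(\lambda+\sigma\hbar,\hbar)\qquad\text{for all }y\in X^T.
\]
\end{lemma}

\begin{proof}
Let $k\geq1$ be minimal with $k\sigma$ integral. Glue $\A^1_z\times X$ to $[(\A^1_u\times X)/\mu_k]$ by $z=u^{-k}$ and $p\mapsto z^{-\sigma}p$. This gives an $X$-bundle $\mathcal E_\sigma$ over a projective line with an orbifold point at $\infty$. The torus $T$ acts on the fibers. A finite cover of $\Gm$ acts by $(z,p)\mapsto(qz,q^\sigma p)$, with equivariant parameter $\hbar$, and it acts trivially over $\infty$. The constant section at $y$ has class $\sigma_y$.

Consider the genus zero twisted stable maps to $\mathcal E_\sigma$ in the section class $\theta$, with one marking over $\infty$. Let $\mathcal M_\theta$ be the open substack on which the marking lies on the section component. On the $\Gm$-fixed locus, this condition says that the cotangent line at the marking has nonzero weight, so it is also closed. Hence $\mathcal M_\theta^{\Gm}$ is proper.

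We may therefore push the virtual class forward along evaluation at $\infty$, after inverting the characters of $T\times\Gm$ that are nontrivial on $\Gm$. Up to a constant from the gerbe, this defines $\eta_\theta$. A fixed map of $T\times\Gm$ over $y$ is the constant section with a tree of class $\theta-\sigma_y$ attached at $z=0$. In the virtual localization formula, the cohomology of the normal bundle $\bigoplus\mathcal O(w(\sigma))$, together with the Euler class of $T_yX_\sigma$, contributes $\Omega_{y,\sigma}$. The tree contributes the other factor.
\end{proof}

For the rest of this section $X$ is spherical and Fano. Fix a strictly dominant cocharacter with fixed locus $X^T$, and let $x$ be its \emph{source}, the fixed point at which all tangent weights are positive. Let $\sigma$ be any dominant cocharacter that is nonnegative on the weights of $T_xX$. For $\beta\in H_2(X,\Z)$, regard $\theta=\beta+\sigma_x$ as a cocharacter of $\hat T$, and put
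\[
n_D=\theta(D)=D\cdot\beta+D_x(\sigma),\qquad N=\theta(c_1)=\delta(\sigma)+\sum m_Dn_D .
\]
For $y_0$ in the open $\hat B$-orbit of $Y$, consider the affine scheme
\[
Z_\theta=\{f\colon\A^1\to Y\ :\ \lim_{z\to\infty}z^{-\theta}f(z)=y_0\}.
\]
It is positively graded by the action $f(z)\mapsto q^\theta f(q^{-1}z)$. The \emph{degree} of an $N$-dimensional positively graded scheme with Hilbert series $H$ is $\lim_{q\to1}(1-q)^NH(q)$. It is preserved by finite birational graded maps.

The open subscheme $M_\theta\subset Z_\theta$ of maps to $Y^\circ$ is the space of sections of $\mathcal E_\sigma$ in class $\theta$ whose value at $\infty$ is the image $x_0$ of $y_0$. Since $\sigma$ is dominant, the bundle on $\PP^1$ associated with $\operatorname{Lie}B$ is globally generated. It maps generically onto the normal bundle $\mathcal N$ of such a section. Hence $H^1(\mathcal N(-1))=0$, and $M_\theta$ is smooth of dimension $N$. Let $\overline M_\theta$ be its closure in $Z_\theta$.

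The next lemma follows Braverman's interpretation of the $J$-function of a flag variety \cite{Bra}. Its dimension count is of the kind used in \cite{Man}.

\begin{lemma}\label{l:enum}
We have $\deg\overline M_\theta=J_{x,\beta}(\sigma,1)\big/\prod_{w\in T_xX}w(\sigma)!$.
\end{lemma}

\begin{proof}
The right side is $\eta_\theta|_x$ at $\lambda=0$, $\hbar=1$. At $\lambda=0$ we may restrict to $x_0$ instead. So it is the $\Gm$-equivariant integral of $1$ over the virtual class of the fiber $\mathcal M_{x_0}$ of $\mathcal M_\theta$.

Choose a very ample line bundle on $X$. Givental's contraction \cite{Giv} replaces the trees of a stable section by base points. It gives a proper equivariant map $\pi$ from $\mathcal M_{x_0}$ to a positively graded affine space of polynomial vectors. On $M_\theta$ it is injective, and it extends to $\overline M_\theta$. The extension is finite, because the only preimage of the vertex is $z^\theta y_0$. It remains to show that the stable sections with trees have image of dimension less than $N$.

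If the trees have anticanonical degrees $d_1,\dots,d_r\geq1$, then the section component varies in dimension $N-\sum d_i$. Apart from discrete data, $\pi$ remembers only this component and the $r$ attaching points. A rational curve that meets the open $G$-orbit is free, so has anticanonical degree at least two. A tree with $d_i=1$ is therefore attached at one of the finitely many points where the section leaves the open orbit. Thus the $i$th point contributes fewer than $d_i$ parameters in every case.
\end{proof}

For $d\in\mathbb N^\Delta$, write $M^F_d$ for the space $M_{d+\sigma_o}$ of the variety $F$. The spaces $Z_\theta$ are close to the local models of Sakellaridis and Wang \cite{SW}.

\begin{proposition}\label{p:deg}
Put $k_D=n_D-\sum_\alpha e_{D\alpha}d_\alpha$. With the convention $0^0=1$,
\[
\deg\overline M_\theta=\sum_{d\,:\ \text{all }k_D\ge0}\deg\overline M{}^F_d\ \prod_{D\in\D}\frac{\kappa_D^{k_D}}{k_D!}.
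\]
\end{proposition}

\begin{proof}
If some $n_D<0$, both sides vanish. Otherwise choose a section $y_0(\tau)$ of $\Y^*$ on which all $s_D=1$, and form the family $\ZZ\to\A^1$ of the graded schemes $Z_\theta$ for the fibers of $\Y$.

\smallskip\noindent\textbf{Step 1}: the special fiber.
By \eqref{e:Y0}, a point $f$ of $\ZZ_0$ is the same as a section $g\in M^F_d$, for some $d$, together with monic polynomials $p_D$ of degree $k_D$. They are related by $s_D(f)=p_D\prod_\alpha s_{D_\alpha}(g)^{e_{D\alpha}}$. By \eqref{e:can}, the stratum indexed by $d$ has dimension
\[
\delta(\sigma)+\sum_\alpha\langle\delta,\alpha^\vee\rangle d_\alpha+\sum_Dk_D=N-\sum_D(m_D-1)k_D .
\]
This is at most $N$, with equality exactly when $k_D=0$ for all colors of type $b$. The graded map from $\overline M{}^F_d\times\prod\A^{k_D}$ to the closure of the stratum is birational. It is finite, because only the vertex maps to the vertex. So the reduced closure has degree $\deg\overline M{}^F_d/\prod k_D!$.

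\smallskip\noindent\textbf{Step 2}: multiplicities.
Let $f$ be a general point of an $N$-dimensional component of $\ZZ_0$. The roots of the $p_D$ are simple and distinct, and $g$ maps them into the open cell. Thus $f$ maps each root of $p_D$ to $\Y^D$, and all other points to $G\Y^*$. Let $z_1,\dots,z_r$ be the roots belonging to colors of type $2a$. By Lemma~\ref{l:chart}, $\Y\to\A^1$ is smooth along $f$ away from the $z_i$.

Near each $z_i$, replace the target $\Y^D$ by $\widetilde\Y^D$. The two agree where $u_0\ne0$. Then $f$ becomes a section $\tilde f$ of a smooth, possibly non-separated, fibration over $\PP^1$. Let $\mathcal N$ be its normal bundle. The globally generated bundle associated with $\operatorname{Lie}\hat B$ maps generically onto $\mathcal N$. Therefore
\begin{equation}\label{e:H1}
H^1(\mathcal N'(-1))=0\quad\text{for each subsheaf $\mathcal N'\subseteq\mathcal N$ containing its image.}
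\end{equation}
In particular, the based deformations of $\tilde f$ are parametrized by a power series ring $\mathcal O$ over $\C[[\tau]]$.

Let $v_i\in\mathcal O$ be the value of $u_1$ at the simple zero of $u_0$ that deforms $z_i$. The differential of $v_i$ is given by a nonzero linear form on the fiber of $\mathcal N$ at $z_i$. This form kills the image of $\operatorname{Lie}\hat B$, since $\tilde f(z_i)$ lies in the $\hat B$-stable locus $\{u_0=u_1=0\}$. By \eqref{e:H1}, the elements $\tau,v_1,\dots,v_r$ are part of a regular system of parameters of $\mathcal O$.

A deformation of $\tilde f$ comes from one of $f$ exactly when $u_2=(u_1^2-\tau\omega)/u_0$ is regular at the $z_i$. So the completed local ring of $\ZZ$ at $f$ is
\[
\mathcal O/(v_1^2-\tau\omega_1,\dots,v_r^2-\tau\omega_r),\qquad\omega_i\in\mathcal O .
\]
It is flat over $\C[[\tau]]$, and its special fiber has multiplicity $2^r=\prod\kappa_D^{k_D}$.

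\smallskip\noindent\textbf{Step 3}: the general fiber.
Hilbert series are constant in the flat closure of the generic fiber of $\ZZ$. By Steps 1 and 2, a general fiber $Z_\theta$ has dimension at most $N$, and its degree is the right side of the proposition.

Let $\mathcal U$ be the union of $G\Y^*$ and the $\Y^D$ with $\kappa_D\neq0$. The maps $f$ that leave $\mathcal U$ form a closed graded subset of $\ZZ$, since they can leave it only at roots of the monic polynomial $\prod s_D(f)$. The special fiber of this subset has dimension less than $N$, and hence so does its general fiber. By Lemma~\ref{l:chart}(c), $Z_\theta\setminus M_\theta$ has dimension less than $N$. Since $M_\theta$ is reduced, $\deg Z_\theta=\deg\overline M_\theta$.
\end{proof}

\section{A criterion for the Gamma conjecture}\label{s:crit}

In this section $X$ is any Fano manifold of dimension $n$ with a $\Gm$-action having isolated fixed points. We write $s$ for the equivariant parameter and regard weights as integers. Let $c_y$ be the sum of the tangent weights at $y$. Let $x$ be the source, with weights $w_1,\dots,w_n>0$, and put $c=c_x$. Since $-K_X$ is ample, $c_y<c$ for $y\neq x$. Fix a real equivariant divisor class $L$ with $L_x=0$, and put $J_k=\sum_{c_1\cdot\beta=k}e^{-L\cdot\beta}J_{x,\beta}$.

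Unless stated otherwise, integrals are over a positive orthant, with measure $d\bt/\bt$. The coefficient of $\bt^m$ in $h$ is written $[\bt^m]h$.

\begin{theorem}\label{t:crit}
Let $W$ be a Laurent polynomial in $n$ variables with positive coefficients, and let $\nu\in\Z^n$. Assume the following.
\begin{enumerate}[label=(\roman*)]
\item The origin is interior to the Newton polytope of $W$.
\item There is an integral linear form $v$ with $v(\nu)=c$ and $v\le1$ on the exponents of $W$, such that the exponents with $v=1$ generate $\Z^n$.
\item For all integers $s\ge1$ and $k\ge0$,
\[
[\bt^{s\nu}]\frac{W^{cs+k}}{(cs+k)!}=\frac{J_k(s,1)}{\prod(sw_i)!}.
\]
\end{enumerate}
Then $\Pi_X(L-c_1\log\epsilon)=\int e^{-\epsilon W}\bt^{s\nu}$ for all $\epsilon>0$ and all $s$ near $0$.
\end{theorem}

We will expand both sides in powers of $\epsilon$. The tool for the right side is the following lemma. The method of continuation is that of \cite{NP,BFP}.

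\begin{lemma}\label{l:G}
Let $V=\sum C_m\bt^m$ have positive coefficients. Suppose that its exponents span the ambient space and have degree one for a linear form $\deg$. Let $h$ run over the primitive integral forms that define the facets of the cone they generate. The integral $G_V(\xi)=\int e^{-V}\bt^\xi$ converges when $\re\xi$ is interior to this cone, and it has the following properties.
\begin{enumerate}[label=(\alph*)]
\item It extends meromorphically, with at most simple poles along the hyperplanes $h(\xi)=-k$, $k\in\mathbb N$.
\item Let $V_h$ be the part of $V$ on which $h=0$, and write $e^{V_h-V}=\sum r_m\bt^m$. The residue along $h(\xi)=-k$ is $\sum_{h(m)=k}r_mG_{V_h}(\xi+m)$.
\item Let $\phi$ be a real linear form with $|\phi(m)|<\pi/2$ on the exponents of $V$, and put $\varrho=1+|\re\xi|$. At any fixed positive distance from the hyperplanes in (a),
\[
|G_V(\xi)|\le C^{\varrho}\,\varrho^{\deg\re\xi}\,e^{-|\phi(\im\xi)|}.
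\]
\end{enumerate}
\end{lemma}

\begin{proof}
Integration by parts gives
\begin{equation}\label{e:ibp}
h(\xi)\,G_V(\xi)=\sum_mC_m\,h(m)\,G_V(\xi+m).
\end{equation}
Each shift on the right raises $h$ by a positive integer and lowers no other facet form. Iterating proves (a).

If $h(\xi)=0$ and $\re\xi$ is interior to that facet, the right side of \eqref{e:ibp} is the integral of a derivative in the direction $h$. It equals the boundary term $G_{V_h}(\xi)$. This is (b) for $k=0$. For $k>0$, take residues in \eqref{e:ibp} and use induction together with the identity $h(m)r_m=-\sum_{m'}C_{m'}h(m')r_{m-m'}$.

For (c), suppose first that all $h(\re\xi)\ge1$. Rotating the contour by $\pm\phi$ multiplies the real part of each monomial by a constant bounded away from zero. This bounds $|G_V(\xi)|$ by $C^\varrho e^{-|\phi(\im\xi)|}G_V(\re\xi)$. Fix an interior point $\xi_0$ with all $h(\xi_0)\le1$, and put $d=\deg(\re\xi-\xi_0)$. Then $\bt^{\re\xi-\xi_0}\le(CV)^d$. By homogeneity $G_V(\re\xi)\le C^\varrho\,\Gamma(\deg\re\xi)$, which gives the bound.

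A general $\xi$ is brought to this range by $O(\varrho)$ applications of \eqref{e:ibp}, each with a form $h$ whose real part is still less than $1$. An application at the point $\xi'$ raises the degree by one, so it costs a factor $C\varrho/|h(\xi')|$. For a fixed $h$, the successive values $h(\xi')$ differ by positive integers and are bounded away from zero. Since $\varrho^j/j!\le e^\varrho$, the total cost is at most $C^\varrho$.
\end{proof}

Write $W=W_0+W_1$, where $W_0$ is the part of $v$-degree one. Let $R_{k,p}$ be the part of $W_1^p/p!$ of degree $p-k$. It vanishes unless $p\le k$. The next lemma turns the coefficient identity (iii) into an identity of integrals.

\begin{lemma}\label{l:source}
The vector $\nu$ is interior to the cone generated by the exponents of $W_0$. For each $k$ and for $\re s\gg0$,
\[
\sum_p(-1)^p\int e^{-W_0}R_{k,p}\,\bt^{s\nu}=J_k(s,-1)\prod\Gamma(sw_i).
\]
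\end{lemma}

\begin{proof}
Hypothesis (iii) says that
\begin{equation}\label{e:coef}
\sum_p[\bt^{s\nu}]\,e^{W_0}R_{k,p}=J_k(s,1)\Big/\prod(sw_i)! .
\end{equation}
Suppose that $\nu$ is interior. Then $\varphi=W_0-\log\bt^\nu$ is proper and strictly convex in $\log\bt$. Let $\varphi_0$ be its minimum. On the compact torus through the minimum point, $\re\varphi$ is maximal only at that point, by (ii). Let $R$ be homogeneous of degree $r$. Rescaling by the grading and applying Laplace's method gives full asymptotic expansions
\begin{align*}
\int e^{-W_0}R\,\bt^{s\nu}&\sim s^{cs+r}e^{-s\varphi_0}(2\pi/s)^{n/2}\,S_R(-s),\\
[\bt^{s\nu}]\,e^{W_0}R&\sim s^{-cs+r}e^{s\varphi_0}(2\pi s)^{-n/2}\,S_R(s).
\end{align*}
The same series $S_R\in\C[[s^{-1}]]$ appears in both, because both come from the same critical point. The functions $\prod\Gamma(sw_i)$ and $1/\prod(sw_i)!$ are the special case $W_0=\sum t_i$, $\nu=(w_i)$, $R=1$. Call their series $S$.

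Consider \eqref{e:coef} for $k=0$. The coefficient is nonzero, so $\nu$ lies in the cone. If $\nu$ is relatively interior to a face of dimension $n'$, only the monomials on that face contribute, and the second expansion has the power $s^{-n'/2}$. Hence $n'=n$. The same comparison shows that $\varphi_0$ agrees with its value in the special case.

For general $k$, \eqref{e:coef} gives $\sum_ps^{p-k}S_{R_{k,p}}(s)=J_k(s,1)S(s)$. Replace $s$ by $-s$ and use $J_k(-s,1)=(-1)^kJ_k(s,-1)$. We find that the two sides of the lemma have the same asymptotic expansion as $s\to+\infty$.

It remains to deduce equality. Integrating along the grading gives
\[
\int e^{-W_0}R\,\bt^{s\nu}=\Gamma(cs+r)\int_{\R^{n-1}}e^{-s\chi}\,RW_0^{-r},\qquad\chi=c\log W_0-\log\bt^\nu .
\]
The function $\chi$ is analytic and proper, with positive definite Hessian. Its minimum $\chi_0$ is determined by $\varphi_0$ and $c$. Integrate over the level sets of $\chi$. After division by $se^{-s\chi_0}$, the last integral becomes a Laplace transform $\int_0^\infty e^{-st}g(t)\,dt$, where $g$ is analytic on $(0,\infty)$ and is a convergent series in $t^{1/2}$ near $0$.

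Such transforms form a vector space that is stable under multiplication by rational functions bounded at infinity. This discussion applies to $\prod\Gamma(sw_i)$ as well. So the difference of the two sides of the lemma, divided by $\Gamma(cs)e^{-s\chi_0}$ and by a large power of $s$, is such a transform. Its asymptotic expansion is zero. Hence $g$ vanishes near $0$, and by analyticity it vanishes everywhere.
\end{proof}

An \emph{expansion} is a formal sum $\sum_eA_e\,\epsilon^{-e(s)}$ over affine functions $e(s)=c_es-k$. Here the slope $c_e$ lies in a finite set of rational numbers, $k$ lies in $\frac1d\mathbb N$ for a fixed $d$, and $A_e$ is a polynomial in $\log\epsilon$ whose coefficients are meromorphic in $s$.

We call an expansion \emph{entire} if, for all $s_0,u_0\in\C$, the finite sum of the terms with $e(s_0)=u_0$ is holomorphic at $s_0$. We call a term \emph{small} if there are $d'\geq1$ and $\kappa>\pi c_e/2$ with the following property. The coefficients of $A_e$ have poles only in $\frac1{d'}\Z$, and for $\re s\ge0$, at any fixed distance from this set, they are bounded by
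\[
C^\varrho\,\varrho^{\,c_e\re s}\,e^{-\kappa|\im s|},\qquad\varrho=1+\re s .
\]

\begin{lemma}\label{l:carlson}
An entire expansion all of whose terms are small is zero.
\end{lemma}

\begin{proof}
Otherwise choose a nonzero term of maximal slope $c_e$. For $\re s_0\gg0$, no other nonzero term has an exponent with the value $e(s_0)$ at $s_0$. So each coefficient $A$ of $A_e$ is holomorphic in a right half-plane.

By the bound and the maximum principle, $A(s)s^{-c_es}$ has exponential type in this half-plane. On a vertical boundary line it decays exponentially, since $\kappa>\pi c_e/2$. By Carlson's theorem \cite[\S5.8]{Tit}, a function of exponential type in a half-plane that decays exponentially on the boundary is zero. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
We show that each side has an entire expansion with slopes at most $c$, that the terms of slope less than $c$ are small, and that the terms of slope $c$ agree. Lemma~\ref{l:carlson}, applied to the difference, then finishes the proof.

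\smallskip\noindent\textbf{Step 1}: the quantum volume.
By \eqref{e:loc}, the left side is the sum of the terms
\[
\epsilon^{-c_ys+c_1\cdot\beta}\,e^{L_y-L\cdot\beta}\,J_{y,\beta}(s,-1)\prod_{w\in T_yX}\Gamma(sw).
\]
For $y\ne x$ some weight is negative, so $\sum|w|>c_y$. Such a term is therefore small, by Lemma~\ref{l:G}(c) for the Gamma function.

The poles occur at rational points $s_0$. Put $\sigma=-s_0$ and $\lambda=s-s_0$, and group the terms according to $\theta=\beta+\sigma_y$. The value $e(s_0)=-\theta(c_1)$ is constant on each group. Let $j_w\in[0,1)$ be the fractional part of $s_0w$. The functional equation of $\Gamma$ gives $\prod\Gamma(sw)=\Omega_{y,\sigma}\prod\Gamma(\lambda w+j_w)$ at $\hbar=-1$. By Lemma~\ref{l:shift}, the sum over a group is therefore a constant times
\[
\int_{X_\sigma}\eta_\theta\;e^{L-c_1\log\epsilon}\;\widehat\Gamma_{X_\sigma}\prod_w\Gamma(w+j_w).
\]
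In the last product $w$ runs over the Chern roots of the normal bundle of $X_\sigma$, for which $j_w>0$. This integral is regular at $\lambda=0$. So the expansion is entire.

\smallskip\noindent\textbf{Step 2}: the integral.
Apply Lemma~\ref{l:G} to $V=\epsilon W$, viewed as a polynomial in $n+1$ variables and graded by the power of $\epsilon$. By (i), the Mellin transform in $\epsilon$ of the right side is $G_V(u,s\nu)$ for $\re u\gg0$. Invert the transform and move the contour to the left. By Lemma~\ref{l:G}(c) the remainder tends to zero. So the right side is the convergent sum of the residues of $\epsilon^{-u}G_V(u,s\nu)$.

A facet $\Theta$ of the Newton polytope, with equation $v_\Theta=1$, contributes poles $u=e(s)$ of slope $v_\Theta(\nu)$. The resulting expansion is entire, because the sum of the residues near $u_0$ is an integral over a fixed small circle.

By Lemma~\ref{l:source}, $\nu$ is interior to the cone over the facet $v=1$. So this facet has slope $c$, and the others have smaller slope. By Lemma~\ref{l:G}(b) and Lemma~\ref{l:source}, its terms are $\epsilon^{-cs+k}J_k(s,-1)\prod\Gamma(sw_i)$. These are the terms with $y=x$ in Step 1.

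Let $\Theta$ be another facet. Its cone does not contain $\nu$, so some linear form $\phi'$ is negative on $\Theta$ and positive on $\nu$. If $\phi'$ is small, then $\phi=\frac\pi2v_\Theta+\phi'$ satisfies
\[
|\phi|<\pi/2\ \text{ on }\Theta,\qquad\phi(\nu)>\tfrac\pi2v_\Theta(\nu).
\]
By Lemma~\ref{l:G}(b), and by Lemma~\ref{l:G}(c) for the facet polynomial, a simple residue coming from $\Theta$ is small.

Several facets may give the same function $e$, or the line $s\nu$ may lie in a polar hyperplane for a facet polynomial. In that case replace $s\nu$ by $s\nu+\zeta\nu_1$ with $\nu_1$ generic. Take $d'$ sufficiently divisible, and keep $s$ at a fixed distance from $\frac1{d'}\Z$. Then there are radii $r\gg r'>0$, independent of $s$, such that
\[
\oint_{|u-e(s)|=r}(u-e(s))^j\,G_V(u,s\nu+\zeta\nu_1)\,du
\]
is holomorphic for $|\zeta|\le r'$. For $|\zeta|=r'$ it is a sum of simple residues, taken at a uniform distance from the remaining polar hyperplanes. So it obeys the required bound on that circle, and hence at $\zeta=0$. These integrals give the coefficients of $A_e$. Thus all terms of slope less than $c$ are small.
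\end{proof}

\section{The mirror of a spherical variety}\label{s:proof}

We return to a smooth spherical Fano variety $X$. Introduce variables $t_D$ for $D\in\D$, and put
\[
\mathbb W(a,t)=\sum_{\gamma\in\Phi}a_\gamma+\sum_{\alpha\in\Delta}q_\alpha E_\alpha(a)+\sum_{D\in\D}\kappa_Dt_D,\qquad q_\alpha=\prod_Dt_D^{e_{D\alpha}}.
\]
By \eqref{e:can}, $\mathbb W$ is homogeneous of degree one when $\deg a_\gamma=1$ and $\deg t_D=m_D$. The substitution $t_D=e^{-\ell_D(\mu)}$ imposes exactly the relations $\prod t_D^{D\cdot\beta}=e^{-L\cdot\beta}$, for $\beta\in H_2(X,\Z)$. It turns $\mathbb W$ into a Laurent polynomial $W$ with exponent lattice $\Z^\Phi\oplus\Xi^\vee$, which has rank $n$. We set $\bt^{\nu(\lambda)}=e^{\mu(\lambda)}\prod a_\gamma^{\gamma(\lambda)}$.

\begin{lemma}\label{l:coef}
With $x$, $\sigma$ and $n_D$ as in Section~\ref{s:sec},
\[
\frac{J_{x,\beta}(\sigma,1)}{\prod_{w\in T_xX}w(\sigma)!}=\Bigl[\prod_\gamma a_\gamma^{\gamma(\sigma)}\prod_Dt_D^{n_D}\Bigr]e^{\mathbb W}.
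\]
\end{lemma}

\begin{proof}
Suppose first that $X=F$. Write $\prod E_\alpha^{d_\alpha}/d_\alpha!=\sum_mC_{d,m}a^m$ and $|d|=\sum d_\alpha$. Expand both sides of Theorem~\ref{t:chow} along a strictly dominant direction, using \eqref{e:loc} and Lemma~\ref{l:G}(b). The terms of maximal slope come from the point $o$ and from the facet $\sum a_\gamma$. Comparing them gives
\[
J^F_{o,d}(\lambda,-1)=(-1)^{|d|}\sum_mC_{d,m}\prod_\gamma\frac{\Gamma(\gamma(\lambda)+m_\gamma)}{\Gamma(\gamma(\lambda))}.
\]
Put $\lambda=-\sigma$ in this identity of rational functions, and use homogeneity and $\sum m_\gamma=|d|-c_1\cdot d$. The result is
\[
J^F_{o,d}(\sigma,1)=\sum_mC_{d,m}\prod_\gamma\frac{\gamma(\sigma)!}{(\gamma(\sigma)-m_\gamma)!},
\]
which is the assertion for $F$.

By Lemma~\ref{l:enum}, this says that $\deg\overline M{}^F_d=[q^d\prod a_\gamma^{\gamma(\sigma)}]e^{W_F}$. The general case now follows from Lemma~\ref{l:enum} and Proposition~\ref{p:deg}.
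\end{proof}

\begin{lemma}\label{l:newton}
The origin is interior to the Newton polytope of $W$.
\end{lemma}

\begin{proof}
Let $h$ be a linear form that is nonnegative on the exponents of $W$. We evaluate $h$ on a monomial through its exponent. There are lines of class $\alpha^\vee$ through every point of $F$. So the case $\sigma=0$ of the preceding proof shows that $q_\alpha$ is a product of monomials of $W_F$. Hence $h(q_\alpha)\ge0$.

If $D$ has type $b$, then $t_D=q_\alpha$ for some $\alpha$. Otherwise $t_D$ occurs in $W$. Thus all $h(t_D)\ge0$. The effective divisor $\sum h(t_D)D$ is numerically trivial, so all $h(t_D)=0$. Now $h$ is a form in the variables $a_\gamma$ alone that is nonnegative on the exponents of $W_F$. Therefore $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
The two forms of the theorem are equivalent by Theorem~\ref{t:chow} and Fubini's theorem. The integrals converge absolutely for all $\lambda$ by Lemma~\ref{l:newton}.

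Let $\sigma$ be a strictly dominant cocharacter with fixed locus $X^T$ and source $x$. Let $\D_x$ be the set of $D\in\D$ that contain $x$. The attracting cell of $x$ is a $B$-stable open affine space, and its complement is the union of the $D\notin\D_x$. So these divisors form a basis of $\Pic X$, and the $\rho(D)$ with $D\in\D_x$ form a basis of $\Xi^\vee$.

Adding $\sum\langle\rho(D),\mu_0\rangle D$ to $L$ multiplies both sides of the theorem by $e^{-\mu_0(\lambda)}$. We may therefore assume that $b_D=0$ for $D\in\D_x$, so that $L_x=0$. The $a_\gamma$ and the $t_D$ with $D\in\D_x$ are then coordinates for $W$, and
\[
\bt^{\nu(\lambda)}=\prod_\gamma a_\gamma^{\gamma(\lambda)}\prod_{D\in\D_x}t_D^{D_x(\lambda)}.
\]
We check the hypotheses of Theorem~\ref{t:crit} for the action of $\sigma$, with $\nu=\nu(\sigma)$. Hypothesis (i) is Lemma~\ref{l:newton}.

The attracting cell is the complement of the zero set of the extremal weight section of a very ample multiple of $-K_X$. Hence $-K_X\sim\sum r_DD$, where $r_D=0$ for $D\in\D_x$ and $r_D>0$ otherwise. Put $v(a_\gamma)=1$ and $v(t_D)=m_D-r_D$. This is compatible with the relations among the $t_D$, and $v(\nu)=c$ by \eqref{e:can}.

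Each monomial of $\mathbb W$ has $v\le1$, with equality exactly when it involves no $t_D$ with $D\notin\D_x$. The monomials with $v=1$ include all $a_\gamma$. For each $D\in\D_x$ they also include either $t_D$ or, in type $b$, the monomials of $t_DE_\alpha$. So their exponents generate the lattice. This proves (ii).

The monomials in $(a,t)$ that specialize to a multiple of $\bt^{s\nu}$ are those of Lemma~\ref{l:coef} for the cocharacter $s\sigma$. The one indexed by $\beta$ specializes to $e^{-L\cdot\beta}\bt^{s\nu}$ and has degree $cs+c_1\cdot\beta$. Summing Lemma~\ref{l:coef} over $c_1\cdot\beta=k$ gives (iii).

Thus the theorem holds near $0$ on the line $\lambda=s\sigma$. These lines are Zariski dense, and both sides are holomorphic near $\lambda=0$. So their Taylor series agree.
\end{proof}

\section{Applications}\label{s:app}

The series \eqref{e:Pi} has terms of both signs and poles in $\lambda$. Theorem~\ref{t:main} and Laplace's method give the following.

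\begin{corollary}
Let $X$ be a smooth spherical Fano variety of dimension $n$. Then $\Pi_X(L)$ extends to an entire function of $\lambda$, which is positive for real $\lambda$. At $\lambda=0$ there is a constant $C>0$ such that
\[
\Pi_X(L-c_1\log\epsilon)\sim C\,\epsilon^{-n/2}\,e^{-\epsilon\min W}\qquad(\epsilon\to\infty),
\]
where the minimum is taken over the positive orthant.
\end{corollary}

By \eqref{e:loc}, the expansion of the integral in $L$ gives the sum of $J_{y,\beta}\prod\Gamma(w)$ over each set of fixed points at which all line bundles have the same weights. The fixed points of a Schubert variety have distinct weights in an ample line bundle. So we obtain the following.

\begin{corollary}
Suppose that the weights of line bundles separate the fixed points of the smooth spherical Fano variety $X$. Then the integral of Theorem~\ref{t:main} determines the equivariant small $J$-function at every fixed point. This applies to every smooth Fano Schubert variety that is spherical for a Levi subgroup.
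\end{corollary}

\begin{example}
Let $G=\mathrm{SL}_2$ act on $X=\PP(\mathrm{Sym}^2\C^2)$. Then $\D$ consists of the invariant conic $E$ and a tangent line $D$, which has type $2a$. Take $L=bE$ and $Q=e^{-2b}$, so that $t_Dt_E^2=Q$. In terms of the Bessel function, the theorem reads
\[
\Pi_X(L)=\int2K_\alpha(2t_D)\,e^{-2t_D-t_E}\,d\mu .
\]
Its Mellin transform in $Q$ is
\[
\Gamma(2u)\int_0^\infty2K_\alpha(2t)\,e^{-2t}\,t^{u-1}dt=\Gamma(u-\alpha)\,\Gamma(u)\,\Gamma(u+\alpha),
\]
in agreement with the toric formula for $\PP^2$. The poles of the middle factor give the contribution of the fixed point in the open orbit.
\end{example}

When $P=B$, the function $\Pi_F$ is, up to a character, the class one Whittaker function of the Langlands dual group. Stade \cite{St1,St2} evaluated several integrals of $\mathrm{GL}_n$ Whittaker functions as products of Gamma functions, settling conjectures of Bump and of Bump and Friedberg. Our argument gives such an identity for every spherical module.

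\begin{corollary}
Let $V$ be a spherical module for a connected reductive group containing the scalars. Define $\D$, $\Xi$ and $F$ from $V$, and take all $b_D=0$. If $\re\lambda$ is strictly dominant and positive on the weights of $V$, then
\[
\int_{\Xi_\R}e^{\mu(\lambda)}\,\Pi_F(L_\mu)\prod_{D\in\D}\exp\bigl(-\kappa_De^{-\langle\rho(D),\mu\rangle}\bigr)\,d\mu=\prod_{w}\Gamma(w(\lambda)),
\]
where $w$ runs over the weights of $V$.
\end{corollary}

\begin{proof}
Let $X=\PP(V\oplus\C)$. For a generic cocharacter $\sigma$ in the stated cone, the source is $0\in V$. The only $B$-stable prime divisor that misses it is the hyperplane at infinity. So the left side is $\int e^{-W_0}\bt^{\nu(\lambda)}$.

The case $k=0$ of Lemma~\ref{l:source} shows that this integral converges on the ray through $\sigma$, and evaluates it there. The domain of convergence is a convex tube, so it contains all the stated $\lambda$. The identity extends by continuity and analyticity.
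\end{proof}

The modules $\C^n\otimes\C^n$, $\C^n\otimes\C^{n-1}$ and $\bigwedge^2\C^n\oplus\C^n$ correspond to the identities of Stade.

\end{document}
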